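\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{convention}[thm]{Convention}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title{Non-stationary compositions near Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study loss of memory in time-dependent systems that have a neutral direction. Let $f$ be the time-one map of a mixing volume-preserving Anosov flow in dimension three, or of the geodesic flow on a closed hyperbolic manifold of any dimension. We prove that every sequence of volume-preserving diffeomorphisms near $f$ forgets its initial distribution at the rate $n^{-A}$. The exponent $A$ is arbitrarily large if the neighborhood is small enough. Within the neighborhood the maps may vary in any way. In contrast with the Anosov case, the rate need not be exponential. The theorem also covers a Heisenberg automorphism, and for its fibered perturbations we show that the worst possible rate is $\exp(-n^{1/2+o(1)})$.
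\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A system whose law of motion changes with time is described by compositions $\cT_n=T_n\circ\dots\circ T_1$ of different maps. It is said to lose memory if any two regular initial distributions become indistinguishable under $\cT_n$. Stenlund \cite{St} proposed that the statistical theory of chaotic maps should largely survive the passage to such compositions. He proved exponential loss of memory for slowly varying Anosov diffeomorphisms of surfaces. The same conclusion is known for expanding maps \cite{OSY} and for collision maps of dispersing billiards \cite{SYZ,DL}. In these systems every direction is either expanded or contracted. A family of explicit piecewise affine maps with a center direction is treated in \cite{LT}.

Mechanical systems run in continuous time, and nothing is expanded or contracted along a trajectory. An Anosov flow mixes in this neutral direction for a different reason, namely that quadrilaterals made of stable and unstable curves fail to close. Chernov \cite{Ch} derived a bound $e^{-c\sqrt n}$ from this mechanism, and exponential bounds were obtained in \cite{Do,Li,TZ1}. These proofs use that a flow moves its orbits isometrically, so that each frequency in the neutral direction can be studied on its own. A time-dependent force, however weak, destroys this structure. The neutral direction is then stretched at a rate that depends on the trajectory.

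The difficulty is already present when a single map near the time-one map of the flow is iterated. Grayson, Pugh and Shub \cite{GPS} proved that volume-preserving perturbations of the time-one map of the geodesic flow on a hyperbolic surface are ergodic. Ergodicity and mixing were later established in great generality \cite{Wi,BW}. These arguments give no rate, and they rely on recurrence, which is unavailable for a sequence of maps. Recently Tsujii and Zhang \cite{TZ2} proved exponential convergence to equilibrium for a single map, not necessarily volume-preserving, near the time-one map of a \emph{generic} volume-preserving Anosov flow in dimension three.

In this paper we prove loss of memory, with a rate, for arbitrary sequences of volume-preserving maps near the time-one map of \emph{any} smooth mixing volume-preserving Anosov flow in dimension three. The same holds near the geodesic flow of a hyperbolic manifold of any dimension. For hyperbolic manifolds of dimension at least three, we know of no earlier rate of mixing valid on a full neighborhood even when all the maps are equal. We also show that the exponential rate of \cite{St} can fail once a neutral direction is present.

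\subsection{Structure of the paper}
The rest of the Introduction contains the assumptions, the main results (Theorems~\ref{thm:main} and~\ref{thm:sharp}), and a technical version (Theorem~\ref{thm:tech}). Section~\ref{sec:geom} collects geometric estimates. Section~\ref{sec:smoothing} states the key result, the Smoothing Lemma, and deduces all the upper bounds from it. The Smoothing Lemma is proved in Section~\ref{sec:proof}, and the counterexample is built in Section~\ref{sec:example}. The appendices contain a lemma on oscillatory phases and the H\"older estimates for the invariant bundles.

\subsection{Compositions near a map with a neutral direction}
Let $\cM$ be a closed connected Riemannian manifold of dimension $D$, with a smooth probability volume $m$. Let $f$ be a $C^\infty$ diffeomorphism that preserves $m$ and a continuous splitting $T\cM=E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. The strong leaves are denoted by $W^s$ and $W^u$. We make the following standing assumptions.
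\begin{itemize}
\item[\bf(A1)] $\dim E^c=1$ and $\sup_{n\in\bZ}\norm{Df^n|E^c}<\infty$.
\item[\bf(A2)] $C^{-1}\le|Df^nv|\,|Df^nv'|\le C$ for all $n\in\bZ$ and all unit vectors $v\in E^s_x$, $v'\in E^u_x$.
\item[\bf(A3)] There is $c>0$ such that, for arbitrarily small $r$, some points $y$, $y'\in W^s(y,r)$ and $y''\in W^u(y,r)$ satisfy
$\operatorname{dist}(W^u_{\rm loc}(y'),W^s_{\rm loc}(y''))\ge cr^2$.
\item[\bf(A4)] $f$ is exponentially mixing for $C^1$ observables, and every leaf of $W^u$ is dense.
\end{itemize}

For the third example below, let $\bR^2\times\bR$ carry the Heisenberg product
\[
(x,z)(x',z')=\bigl(x+x',\,z+z'+\tfrac12\omega(x,x')\bigr),
\]
where $\omega$ is the area form. Let $\mathcal H$ be its quotient by the left action of $\bZ^2\times\frac12\bZ$, and let $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

\begin{lem}\label{lem:examples}
Assumptions (A1)--(A4) hold for
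\begin{enumerate}
\item the time-one map of any $C^\infty$ mixing volume-preserving Anosov flow on a 3-manifold, such as the geodesic flow of a negatively curved surface;
\item the time-one map of the geodesic flow on a closed real hyperbolic manifold of any dimension;
\item the automorphism $f(x,z)=(\mathsf Ax,z)$ of $\mathcal H$.
\end{enumerate}
\end{lem}

A sequence $(T_n)$ of $m$-preserving $C^3$ diffeomorphisms is \emph{$(R,\ve)$-admissible} if $\norm{T_n}_{C^3}\le R$ and $d_{C^1}(T_n,f)\le\ve$ for all $n$.

\begin{convention}
We fix $f$ and $R>\norm f_{C^3}$. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends neither on the admissible sequence, nor on time, nor on the small scale $\delta$ used below. Unmarked norms and inner products are those of $L^2(m)$, and $H^1$ is the usual Sobolev space.
\end{convention}

\begin{thm}[Loss of memory]\label{thm:main}
For every $A>0$ there are $\ve>0$ and $C>0$ with the following property. For every $(R,\ve)$-admissible sequence, all probability densities $\rho^1,\rho^2\in H^1$, all $g\in H^1$ and all $n\ge1$,
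\[
\left|\int g\circ\cT_n\,\rho^1\,dm-\int g\circ\cT_n\,\rho^2\,dm\right|\le Cn^{-A}\norm{\rho^1-\rho^2}_{H^1}\norm g_{H^1}.
\]
\end{thm}

By approximation, the left side tends to zero for all integrable densities and all continuous $g$. By mollification, it decays like any prescribed power for H\"older data, after decreasing $\ve$.

The theorem also applies in continuous time. Let $X$ generate one of the flows in Lemma~\ref{lem:examples}. Then the non-autonomous flow of $X+V_t$ loses memory at the rate $t^{-A}$ whenever the fields $V_t$ are divergence-free and uniformly $C^3$-small. In dimension three this settles which smooth volume-preserving Anosov flows lose memory under all such forcings: exactly the mixing ones.

A \emph{fibered} sequence on $\mathcal H$ is one of the form $T_n(x,z)=(\mathsf Ax,z+\sigma_n(x))$, with $\sigma_n$ a function on the torus $\bR^2/\bZ^2$.

\begin{thm}[The rate need not be exponential]\label{thm:sharp}
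Let $f$ be the automorphism of $\mathcal H$ in Lemma~\ref{lem:examples}.
\begin{enumerate}
\item[(a)] If $\ve$ is small, Theorem~\ref{thm:main} holds for fibered admissible sequences with $n^{-A}$ replaced by $e^{-c\sqrt n}$, for some $c>0$.
\item[(b)] Let $q\ge1$ be an integer. Every $C^\infty$ neighborhood of $f$ contains a fibered sequence for which there are $C^q$ densities $\rho^1,\rho^2$, a $C^q$ function $g$ and a constant $C$ such that, for infinitely many $n$,
\[
\left|\int g\circ\cT_n\,(\rho^1-\rho^2)\,dm\right|\ge\exp\bigl(-C\sqrt{n\ln n}\bigr).
\]
\end{enumerate}
\end{thm}

Thus arbitrarily weak forcing of an exponentially mixing system can slow it down to a stretched exponential rate, with the same exponent $\frac12$ as in Chernov's bound.

Three questions are left open. We do not treat sequences that fail to preserve volume. Assumption (A2) excludes variable curvature in higher dimensions. We also do not know whether the rate in Theorem~\ref{thm:main} can be improved to a stretched exponential in general.

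\begin{proof}[Proof of Lemma~\ref{lem:examples}]
Assumption (A1) is clear. Assumption (A2) follows from preservation of volume in case (1), and from the explicit derivatives in cases (2) and (3).

Exponential mixing is proved in \cite{TZ1} for case (1), in \cite{Li} for case (2), and in \cite{GS} for case (3). The strong leaves of a mixing Anosov flow are dense \cite{Pl}. In case (3) the unstable leaves are the orbits of a nilflow that projects to an irrational flow on the torus, and so they are dense \cite{AGH}.

In cases (2) and (3), $E^s$ and $E^u$ are smooth and span a contact structure, which gives (A3). In case (1) the strong foliations are not jointly integrable \cite{Pl}. Hence some small rectangle in a local product chart has nonzero temporal distance, this being the time by which the corresponding quadrilateral fails to close. The weak foliations are $C^1$ \cite{HK}, and temporal distance is additive under subdivision. One of the $N^2$ pieces of a regular subdivision therefore has sides $O(1/N)$ and temporal distance at least $cN^{-2}$.
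\end{proof}

\subsection{Functions of given resolution}\label{sec:resolution}
Let $L^2_0$ be the space of square-integrable functions of mean zero, and put
\[
\cB_\delta=\{h\in L^2_0:\ \norm h\le1,\ \norm{dh}\le1/\delta\}.
\]
The oscillation of $h$ at scale $w$ on a set $V$ is defined by
\[
\Omega_w(h;V)^2=w^{-D}\int_V\int_{B(x,w)}|h(x)-h(y)|^2\,dm(y)\,dm(x),
\]
and $\Omega_w(h)=\Omega_w(h;\cM)$. Mollification shows that
\begin{equation}\label{eq:Kfunc}
\Omega_w(h)\asymp\inf_H\bigl(\norm{h-H}+w\norm{dH}\bigr).
\end{equation}
In particular, $\Omega_{w'}\lesssim\Omega_w$ if $w'\lesssim w$.

Cover $\cM$ by finitely many charts in which $m$ is Lebesgue measure, and take smooth cutoffs $\chi_i$ with $\sum\chi_i^2=1$. Let $\phi_\delta$ be the rescaling to width $C\delta$ of a fixed smooth, even, compactly supported probability density. Define operators on $L^2_0$ by
\[
J_\delta h=\bigl(\phi_\delta*(\chi_ih)\bigr)_i,\qquad K_\delta=J_\delta^*J_\delta .
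\]
Then $0\le K_\delta\le1$, and $\norm{h-K_\delta h}\lesssim\Omega_\delta(h)$ by \eqref{eq:Kfunc}. If $C$ is large and $\delta$ is small, $J_\delta^*$ maps the unit ball into $\cB_\delta$, and into a ball of radius $O(\delta^{-D})$ in $C^1$.

\subsection{Main contributions}
The technical version of our result says that information at resolution $\delta$ is lost in time $O(\ln(1/\delta))$. Let $\cC(\delta,n)$ be the supremum of $|\ip{h,g\circ\cT_n}|$ over $h,g\in\cB_\delta$ and over all $(R,\ve)$-admissible sequences.

\begin{thm}\label{thm:tech}
There are $\ve>0$, $\delta_0\in(0,1)$ and an integer $n_0\ge\ln(1/\delta_0)$ such that, with $\delta_j=\delta_0^{4^j}$ and $n_j=4^jn_0$,
\[
\cC(\delta_j,n_j)\le\tfrac12\qquad\text{for all }j\ge0 .
\]
\end{thm}

This is a logarithmic bound on a dissipation time, in the spirit of \cite{FW}. The proof is a quantitative form of the Hopf argument of \cite{GPS,BW}: a function that is almost constant along both strong foliations is almost constant. It needs no recurrence, no center foliation and no Markov partition.

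As in \cite{Ch,Do}, we need small quadrilaterals that fail to close. The obstacle is that a long sequence of small perturbations can cancel the twist of the quadrilaterals of a given shape almost exactly. This is how the example of Section~\ref{sec:example} works. There are two new ingredients.

First, the twist cannot be cancelled for all shapes at once. It is approximately a sum of a term that depends on the past and a term that depends on the future. Consequently the macroscopic twist is an alternating sum of the twists of boundedly many microscopic shapes (Lemma~\ref{lem:stair}).

Second, the gap of a small quadrilateral has the form $P(s)\cdot u-Q(u)\cdot s$, where $P$ and $Q$ are rough. Such functions are close relatives of the templates of \cite{Ts,TZ1}. We show that a phase of this form causes a definite cancellation whenever it is not small, with no regularity assumption on $P$ and $Q$ (Lemma~\ref{lem:rigid}). The proof borrows the self-correction argument of \cite{BLR}.

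\section{Distortions and quadrilaterals}\label{sec:geom}

\subsection{Invariant bundles}
Extend one-sided sequences by $T_n=f$ for $n\le0$. From now on sequences are indexed by $\bZ$, so that shifts of admissible sequences are admissible. Let $\cT_{n,k}$ be the evolution from time $k$ to time $n$, for any integers $k$ and $n$, and let $\cT_n=\cT_{n,0}$. For a point $x$ and a function $h$ given at time $0$, write $x_t=\cT_tx$ and $h_t=h\circ\cT_t^{-1}$. Fix $\Lambda\ge1$ with $\norm{DT_n^{\pm1}}\le e^\Lambda$.

For small $\ve$, the cone criterion gives an invariant splitting $E^s\oplus E^c\oplus E^u$ at each time. It tends uniformly to the splitting of $f$ as $\ve\to0$. The bundle $E^s$ is contracted forward in time, and $E^u$ backward in time, like $Ce^{-\lambda n}$ for a fixed $\lambda>0$. We write $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$. Assumptions (A1) and (A2), together with preservation of volume, force $\dim E^s=\dim E^u=:d$. Put
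\[
a_{n,k}(x)=|\det D_x\cT_{n,k}|_{E^u}|^{1/d}.
\]

\begin{lem}\label{lem:standard}
For every $\theta>0$ the following statements hold if $\ve$ is small enough, with constants that may depend on $\theta$.
\begin{enumerate}
\item[(a)] For a unit vector $v$ in $E^u$, $E^c$ or $E^s$, the length $|D\cT_{n,k}v|$ equals $a_{n,k}$, $1$ or $a_{n,k}^{-1}$, respectively, up to a factor $Ce^{\theta|n-k|}$.
\item[(b)] All the invariant bundles are H\"older continuous with exponent $1-\theta$.
\item[(c)] $E^s$ and $E^u$ are tangent to invariant foliations with uniformly $C^3$ leaves. The local leaves tend uniformly to those of $f$ as $\ve\to0$.
\item[(d)] Unstable holonomies over bounded distances, between smooth uniformly transverse disks, are $(1-\theta)$-H\"older. They are absolutely continuous, with Jacobians bounded above and below.
\end{enumerate}
\end{lem}

Parts (a) and (b) are proved in Appendix~\ref{app:holder}. Parts (c) and (d) are the classical theorems of \cite{HPS,BP,PSW}, where the pinching condition for the exponent $1-\theta$ is supplied by (a). Their proofs use only uniform estimates along individual orbits, so they apply to sequences without change. Part (d) is used only in the last step of Section~\ref{sec:proof}.

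\subsection{Approximate bundles}
By (b) and mollification, each invariant bundle lies within any prescribed angle $\alpha$ of a smooth distribution with Lipschitz constant $O(\alpha^{-2\theta})$. We call this an \emph{approximation with accuracy $\alpha$} and mark it with a tilde.

\begin{lem}[Inserting noise]\label{lem:insert}
Let $(\tilde E^1,\tilde E^2)$ be approximations of $(E^{cu},E^s)$ or of $(E^u,E^{cs})$, with small accuracy and with Lipschitz constants at most $\Gamma$, where $\Gamma\ge1$. For $F,G\in L^2_0\cap H^1$ and small $\delta$,
\[
|\ip{F-K_\delta F,G}|\lesssim\delta\Bigl(\norm{dF|_{\tilde E^1}}\,\norm G+\norm F\,\norm{dG|_{\tilde E^2}}+\Gamma\norm F\,\norm G\Bigr).
\]
\end{lem}
\begin{proof}
Work in one chart, with $F,G$ replaced by $\chi_iF,\chi_iG$. It suffices to bound
\[
\frac d{d\sigma}\int F(x+\sigma v)G(x)\,dx=\int(v\cdot\nabla F)(x+\sigma v)\,G(x)\,dx
\]
for $|v|\lesssim\delta$ and $0\le\sigma\le1$. Write $v=v_1(x)+v_2(x)$, with $v_1(x)\in\tilde E^1(x+\sigma v)$ and $v_2(x)\in\tilde E^2(x)$. These fields have size $O(\delta)$ and Lipschitz constant $O(\Gamma\delta)$. Estimate the term with $v_1$ directly, and integrate by parts in the term with $v_2$.
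\end{proof}

\begin{lem}[Frames]\label{lem:frame}
Let $X_1,\dots,X_D$ be bounded, uniformly independent vector fields on a ball $V$, with Lipschitz constant $\Gamma$ and flows $\Phi_i^\tau$. Let $V'$ be the concentric ball of half the radius. If $w$ and $w\Gamma$ are small, then
\[
\Omega_w(h;V')\lesssim\max_i\sup_{|\tau|\le Cw}\norm{h\circ\Phi_i^\tau-h}_{L^2(V'')},
\]
where $V''$ is the $Cw$-neighborhood of $V'$.
\end{lem}
\begin{proof}
The map $(\tau_i)\mapsto\Phi_D^{\tau_D}\circ\dots\circ\Phi_1^{\tau_1}(x)$ is uniformly bi-Lipschitz on a cube of side $Cw$, and its image contains $B(x,w)$. Each $\Phi_i^{\tau_i}$ has Jacobian close to $1$. Telescoping along the $D$ steps gives the claim.
\end{proof}

\subsection{Charts and gaps}
Let $y$ be a point at some time. Write its local leaves as $\exp_y w^u(u)$ and $\exp_y w^s(s)$, where $w^u$ and $w^s$ are graph parametrizations over $u\in E^u_y$ and $s\in E^s_y$. Let $e^c$ be a unit vector in $E^c_y$. The \emph{chart at $y$} is
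\[
(u,s,z)\mapsto\exp_y\bigl(w^u(u)+w^s(s)+ze^c\bigr).
\]
These charts are uniformly $C^3$, and the two local leaves of $y$ are coordinate planes. Near the origin, $E^u$ is the graph of a linear map over the $u$-plane. We call the $z$-component of this map the \emph{slope} of $E^u$, and denote its value at $(0,s,0)$ by $P(s)$. Likewise $Q(u)$ is the slope of $E^s$ at $(u,0,0)$. Put
\[
\Delta(s,u)=P(s)\cdot u-Q(u)\cdot s .
\]

For small $s$ and $u$, the projections of $W^u(0,s,0)$ and $W^s(u,0,0)$ to the $(u,s)$-plane meet in one point. The \emph{gap} $\gamma(s,u)$ is the $z$-coordinate of the first leaf minus that of the second, over this point. It vanishes if $s=0$ or $u=0$. For any function of $(s,u)$, and pairs $(s,s')$ and $(u,u')$, we write
\[
\square\gamma=\gamma(s,u)-\gamma(s',u)-\gamma(s,u')+\gamma(s',u').
\]

\begin{lem}[Gap formula]\label{lem:gap}
Let $\theta\le1/20$, let $r$ be small, and let $|u|,|s|\le r$.
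\begin{enumerate}
\item[(a)] If $|z|\le r^{1.7}$, the bundles at $(u,s,z)$ make angles $O(r^{1-\theta})$ with the corresponding coordinate planes. The slopes of $E^u$ and $E^s$ there are $P(s)+O(r^{1.4})$ and $Q(u)+O(r^{1.4})$.
\item[(b)] $\gamma(s,u)=\Delta(s,u)+O(r^{2.4})$, and $\gamma(s,u)=O(r^{2-\theta})$.
\item[(c)] In the chart at the image of $y$ under the next map, the gap between the image leaves is $b\,\gamma(s,u)+O(r^{2.4})$. Here $b$ is the multiplier of that map on $E^c_y$.
\end{enumerate}
\end{lem}
\begin{proof}
The angle bounds follow from H\"older continuity. Write $W^u(0,s,0)$ as the graph of a function $\psi(u)$. Since $E^u$ is tangent to the $u$-plane along that plane, $|D\psi|\lesssim|\psi|^{1-\theta}$. Hence $|\psi|\le2r$ and $|D\psi|\lesssim r^{1-\theta}$ for $|u|\le r^{1/2}$. Interpolation with the $C^3$ bound gives $|D^2\psi|\lesssim r^{1/2-\theta}$ for $|u|\le r$. The slope along this leaf is therefore $P(s)+O(r^{1.4})$. The point $(u,s,z)$ lies within $O(r^{1.7})$ of the leaf, so H\"older continuity gives (a) for $E^u$. The case of $E^s$ is symmetric.

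The two projections meet at $(u,s)+O(r^{2-\theta})$. Integrating the slopes up to this point gives (b).

For (c), the segment $\gamma\,\partial_z$ joining the two leaves is mapped to $b\gamma\,\partial_z+O(r|\gamma|)$. The image leaves have slopes $O(r^{1-\theta})$, so the new gap is $b\gamma+O(r|\gamma|)$.
\end{proof}

We also need a distortion bound. Take $t\le k$ and use the charts along the orbit of $y$. The map
\begin{equation}\label{eq:dist}
(D_{y_t}\cT_{k,t}|_{E^s})^{-1}\circ\cT_{k,t}\quad\text{on the $r$-ball of the stable leaf of $y_t$}
\end{equation}
has derivative $I+O(r)$, uniformly in $k$ and $t$. Indeed, the nonlinearity at step $j$ is $O(re^{-\lambda(j-t)})$, and by Lemma~\ref{lem:standard}(a) conjugating it back to time $t$ costs only a factor $Ce^{2\theta(j-t)}$. The same holds for unstable leaves with time reversed.

\section{Smoothing Lemma and the proof of the upper bounds}\label{sec:smoothing}

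Throughout, $L=\ln(1/\delta)$.

\begin{lem}[Smoothing Lemma]\label{lem:smoothing}
For every $\beta>0$ there is $\ve>0$ such that the following holds for admissible sequences and small $\delta$. Let $F,G\in C^1(\cM)$ satisfy $\norm F,\norm G\le1$. Suppose that, pointwise and for all $|t|\le L/\lambda$,
\[
|dF_t|,\ |dG_t|\le\delta^{-\beta},\qquad|dF_t|_{E^u}|\le\delta,\qquad|dG_t|_{E^s}|\le\delta .
\]
Put $\eta=\norm{F-G}+\delta^{1/200}$. Then
\begin{enumerate}
\item[(a)] $\Omega_\delta(G)\lesssim\eta+\delta\norm{dG|_{E^c}}$;
\item[(b)] $\Omega_{\delta^{0.96}}(G)\lesssim\eta+\Omega_\delta(G)$.
\end{enumerate}
\end{lem}

Part (b) is the substance. It says that a function which is almost constant along both foliations is smooth on a scale larger, by a power, than the one we started from.

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
\emph{Constants.} Put $C_0=(5D+13)/\lambda$ and $\ell=2\lceil C_0L\rceil$. Choose $\beta$ so that
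\[
\delta^{-5D}e^{\Lambda(\ell/2+6L/\lambda)}\le\delta^{-\beta/3}
\]
for small $\delta$. This fixes the constants in the Smoothing Lemma. We then choose, in this order, a large integer $N$, a constant $C_*\ge2(N+2)C_0+1$, a small $\delta_0$, the integer $n_0=\lceil C_*\ln(1/\delta_0)\rceil$, and finally $\ve$.

\emph{The case $j=0$.} A function $h\in\cB_\delta$ is within $O(\delta)$ of $K_{\delta^2}h$, whose $C^1$ norm is $O(\delta^{-2D})$. By (A4), the correlations of functions in $\cB_\delta$ under $f^n$ are at most $C\delta+C\delta^{-4D}e^{-cn}$. This is less than $1/4$ at $(\delta_0,n_0)$ if $C_*$ is large and $\delta_0$ is small. The same smoothing shows that $\cC(\delta_0,n_0)\le1/2$ for small $\ve$.

\emph{Induction.} Write $\delta=\delta_j$ and $n=n_j$. Assume $\cC(\delta,n)\le1/2$, and let $h,g\in\cB_{\delta^4}$. We must bound $\ip{h_{4n},g}$.

Apply Lemma~\ref{lem:standard} with $\theta=1/(100\Lambda C_*)$. Over times up to $4n$, lengths in $E^c$ then change by factors $O(\delta^{-0.1})$. Approximations with accuracy $e^{-4\Lambda n}$ have Lipschitz constant $\Gamma\lesssim\delta^{-0.1}$. We use these approximations in Lemma~\ref{lem:insert}.

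Let $s_i=4n-i\ell$ for $0\le i\le N$, so that $s_N\ge2n+\ell$. Define
\[
g^0=g,\qquad\varphi^i=g^{i-1}\circ\cT_{s_{i-1},s_i},\qquad g^i=K_{\delta^5}\varphi^i .
\]
We have $\norm{dh_{s_i}|_{\tilde E^{cu}}}\lesssim\delta^{-4.1}$ and $\norm{d\varphi^i|_{\tilde E^s}}\lesssim1$. By Lemma~\ref{lem:insert},
\begin{equation}\label{eq:ins1}
\ip{h_{4n},g}=\ip{h_{s_i},g^i}+O(N\delta^{0.8})\qquad\text{for all }i.
\end{equation}

Since $0\le K_{\delta^5}\le1$,
\[
\norm{\varphi^i-g^i}^2\le\norm{g^{i-1}}^2-\norm{g^i}^2 .
\]
The right sides add up to at most $1$. So we can fix $i\ge2$ with $\norm{\varphi^i-g^i}\lesssim N^{-1/2}$. At the time $t_*=s_i+\ell/2$ consider
\[
F=g^i\circ\cT_{s_i,t_*},\qquad G=g^{i-1}\circ\cT_{s_{i-1},t_*}.
\]
Then $\norm{F-G}\lesssim N^{-1/2}$ and $\norm{dG|_{E^c}}\lesssim\delta^{-5.1}$.

Both $g^i$ and $g^{i-1}$ have $C^1$ norm $O(\delta^{-5D})$. By the choice of $C_0$ and $\beta$, the Smoothing Lemma applies to $F$ and $G$, with time origin $t_*$, at every scale between $\delta^6$ and $\delta^{1/2}$. Use part (a) at the scale $\delta^6$, and then part (b) a fixed number of times. This gives
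\[
\Omega_{\delta^{1/2}}(G)\lesssim N^{-1/2}+\delta^{1/400}.
\]
Hence $g'=K_{\delta^{1/2}}G$, which lies in $\cB_{\delta^{1/2}}$, satisfies
\begin{equation}\label{eq:ins2}
\ip{h_{4n},g}=\ip{h_{t_*},g'}+O(N^{-1/2})+o(1),
\end{equation}
where $o(1)$ refers to $\delta\to0$.

Now insert $K_\delta$ at the time $t_*-2n\ge\ell$, and then at the time $t_*-n$. This time use Lemma~\ref{lem:insert} for the pair $(E^u,E^{cs})$. At each insertion, the function arriving from the past has derivative $O(1)$ in $L^2$ along $\tilde E^u$. The pullback of $g'$ has derivative $O(\delta^{-0.6})$ in $L^2$ along $\tilde E^{cs}$. The errors are therefore $O(\delta^{0.4})$.

With $h'=K_\delta h_{t_*-2n}\in\cB_\delta$, we obtain
\[
|\ip{h_{t_*},g'}|\le\norm{J_\delta(h'\circ\cT_{t_*-2n,\,t_*-n})}\;\norm{J_\delta(g'\circ\cT_{t_*,\,t_*-n})}+o(1).
\]
Since $J_\delta^*$ maps the unit ball into $\cB_\delta$, each factor is at most $\cC(\delta,n)\le1/2$. Together with \eqref{eq:ins2}, this gives
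\[
\cC(\delta^4,4n)\le\tfrac14+CN^{-1/2}+o(1).
\]
The constant $C$ comes from the Smoothing Lemma and does not depend on $N$ or $C_*$. The right side is at most $1/2$ if $N$ is large and $\delta_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=\rho^1-\rho^2$. We may assume that $g$ has mean zero and that $\norm h_{H^1}=\norm g_{H^1}=1$. Fix an integer $M\ge2A$. Divide the positive time axis into $M$ intervals of length $n_0$, followed by $M$ intervals of length $n_1$, and so on. Let $0=\tau_0<\tau_1<\cdots$ be the endpoints, and put $\delta(i)=\delta_j$ when $\tau_i-\tau_{i-1}=n_j$.

Given a large $n$, choose $I$ with $\tau_{I+1}\le n<\tau_{I+2}$. Then $2^{-I}\lesssim n^{-M/2}$. Define, downward from $i=I$,
\[
\psi^I=J_{\delta(I)}(g\circ\cT_{n,\tau_I}),\qquad g^i=J^*_{\delta(i)}\psi^i,\qquad\psi^i=J_{\delta(i)}(g^{i+1}\circ\cT_{\tau_{i+1},\tau_i}).
\]
Because $\cB_{\delta(i)}\subset\cB_{\delta(i+1)}$, Theorem~\ref{thm:tech} gives $\norm{\psi^i}\le\frac12\norm{\psi^{i+1}}$. Thus $\norm{\psi^i}\le2^{i-I}$.

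We have $\tau_{i+2}\le C_M\ln(1/\delta(i))$. Choose $\theta$, and hence $\ve$, small depending on $M$. Then the distortion of $E^c$ up to time $\tau_i$ is $O(\delta(i)^{-1/2})$. So is the Lipschitz constant of the approximations with accuracy $e^{-\Lambda\tau_{i+2}}$. By Lemma~\ref{lem:insert}, the insertion of $K_{\delta(i)}$ at time $\tau_i$ changes the correlation by $O(\delta(i)^{1/2}2^{i-I})$. Therefore
\[
|\ip{h_n,g}|\lesssim2^{-I}\Bigl(1+\sum_i2^i\delta(i)^{1/2}\Bigr)\lesssim n^{-A}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
For a fibered sequence, $E^{cu}$ is the fixed smooth bundle that projects to the unstable direction of $\mathsf A$. Moreover $\norm{D\cT_t^{-1}|E^{cu}}\lesssim1$ for $t\ge0$. So $\norm{dh_t|_{E^{cu}}}\lesssim1$ at all times, and only $E^s$ needs to be approximated.

Repeat the preceding proof with all intervals of one length $n_j$, using accuracy $e^{-3\Lambda n_j}$. The result is
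\[
|\ip{h_n,g}|\lesssim2^{-n/n_j}+\delta_j^{1/2}.
\]
Since $\ln(1/\delta_j)\asymp n_j$, it remains to choose $n_j\asymp\sqrt n$.
\end{proof}

\section{Proof of the Smoothing Lemma}\label{sec:proof}

\subsection{Outline of the proof}
We must control the oscillation of $G$ along $E^c$. We first show that every point of a fixed open set has a time at which its orbit lies in a small box whose gap function is not degenerate. In such a box, invariance along both foliations excludes high frequencies in the $z$-direction. A covering argument carries this information back to time $0$. Finally, unstable holonomy spreads it from the open set to all of $\cM$.

Fix $\theta$ small, depending only on $\beta,\lambda,\Lambda$, and use approximations with accuracy $\delta^{\beta+2\Lambda/\lambda+2}$. We may then assume that their Lipschitz constants are at most $\delta^{-0.001}$. The same bound holds for all factors $Ce^{C\theta L/\lambda}$ that occur below. At all times $|t|\le L/\lambda$, the derivative of $F_t$ along $\tilde E^u$ and that of $G_t$ along $\tilde E^s$ are $O(\delta)$.

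Apply Lemma~\ref{lem:frame} to local frames of $\tilde E^u,\tilde E^s,\tilde E^c$. A short flow along $\tilde E^s$ changes $G_t$ by $O(\delta)$. A short flow along $\tilde E^u$ changes it by $O(\eta)$ in $L^2$, by comparison with $F_t$. Hence, for $w\le\delta^{1/2}$,
\begin{equation}\label{eq:frame}
\Omega_w(G_t)\lesssim\eta+\norm{G_t-H}+w\norm{dH|_{\tilde E^c}}\qquad\text{for any }H\in H^1 .
\end{equation}
Taking $t=0$ and $H=G$ proves part (a).

For part (b), we redefine $\eta$ by adding $\Omega_\delta(G)$ to it. By \eqref{eq:Kfunc} there is $H$ with $\norm{G-H}+\delta\norm{dH}\lesssim\eta$. Then $\norm{dH_t|_{\tilde E^c}}\lesssim\delta^{-1.001}\eta$, and \eqref{eq:frame} gives
\begin{equation}\label{eq:cont}
\Omega_{C\delta^{1.01}}(G_t)\lesssim\eta\qquad\text{for }|t|\le L/\lambda .
\end{equation}

\subsection{Twisted boxes}
A small radius $r_0$, independent of $\delta$, will be fixed in Lemma~\ref{lem:stair}. Let $y$ be a point at time $0$ and write $a_t=a_{t,0}(y)$. A \emph{window} is a pair of integers $t\le0\le t'$. For $t\le k\le t'$, define two ellipsoids at $y_k$:
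\[
S=D\cT_{k,t}\{s\in E^s_{y_t}:|s|\le r_0\},\qquad U=D\cT_{k,t'}\{u\in E^u_{y_{t'}}:|u|\le r_0\}.
\]
Call $k$ \emph{central} for the window if $a_k^2\asymp a_ta_{t'}$. Central times exist, and any two of them differ by $O(1)$. At a central time, all semi-axes of $S$ and $U$ equal
\begin{equation}\label{eq:r}
r=r_0(a_t/a_{t'})^{1/2}\lesssim r_0e^{-\lambda(t'-t)/2}
\end{equation}
up to a factor $Ce^{C\theta(t'-t)}$, by Lemma~\ref{lem:standard}(a).

The \emph{grid} consists of the multiples of $p=\lfloor L/(1000\Lambda)\rfloor$ in $[-L/\lambda,L/\lambda]$. It has boundedly many elements. Given $\varrho>0$, a triple $(t,k,t')$ of grid times as above is \emph{twisted at $y$} if both of the following hold:
\begin{itemize}
\item all semi-axes of $S$ and $U$ lie in $[\delta^{0.46},\delta^{0.445}]$;
\item in the chart at $y_k$, we have $|\square\Delta|\ge\delta^{0.94}$ with probability at least $\varrho$, when $s,s'\in2S$ and $u,u'\in2U$ are independent and uniform.
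\end{itemize}

\begin{lem}\label{lem:stair}
There are arbitrarily small $r_0$ for which one can find $\varrho>0$ and a ball $V\subset\cM$ with the following property. If $\ve$ and $\delta$ are small, some triple is twisted at each $y\in V$.
\end{lem}
\begin{proof}
\emph{Step 1: the twist of a window.} For $t\le0$, a \emph{stable frame of level $t$} consists of $d$ pairs of points in the $r_0$-ball of the stable leaf of $y_t$. We require that the matrix of their $d$ differences, in the chart, have inverse of norm at most $C/r_0$. Define unstable frames of level $t'\ge0$ in the same way. Suppose that a frame has been chosen at every level.

Take a window $(t,t')$ and a central time $k$. Map the two frames to time $k$, obtaining pairs $(s_i,s_i')$ in $2S$ and $(u_j,u_j')$ in $2U$. Let $b_k$ be the multiplier of $D_y\cT_k$ on $E^c$. Define a bilinear form $c_{t,t'}$ on $E^s_y\times E^u_y$ by
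\[
c_{t,t'}\bigl(D\cT_k^{-1}(s_i-s_i'),\,D\cT_k^{-1}(u_j-u_j')\bigr)=b_k^{-1}\,\square\gamma(s_i,s_i';u_j,u_j'),
\]
where $\gamma$ is the gap in the chart at $y_k$. By \eqref{eq:dist} and Lemma~\ref{lem:standard}(a), the arguments on the left form bases. Their singular values are $r_0a_t$ and $r_0/a_{t'}$, up to factors $Ce^{C\theta(t'-t)}$. The product of these two numbers is $r^2$.

An error $O(r^{2.4}e^{C\theta(t'-t)})$ in the gaps therefore changes $c_{t,t'}$ by at most
\[
Cr^{0.4}e^{C\theta(t'-t)}\lesssim\epsilon(t,t'):=r_0^{0.4}e^{-\lambda(t'-t)/10}.
\]
When $k$ is changed by one, Lemma~\ref{lem:gap}(c) produces an error of this kind. The bases change by the relative amount $O(re^{C\theta(t'-t)})$, which has a smaller effect by Lemma~\ref{lem:gap}(b). So $c_{t,t'}$ is independent of the central time up to $O(\epsilon(t,t'))$.

\emph{Step 2: past and future separate.} By Lemma~\ref{lem:gap}(b), we may replace $\square\gamma$ by
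\[
\square\Delta=\bigl(P(s_i)-P(s_i')\bigr)\cdot(u_j-u_j')-\bigl(Q(u_j)-Q(u_j')\bigr)\cdot(s_i-s_i').
\]
For fixed $k$, the first term defines a bilinear form that depends only on the stable frame. The second defines one that depends only on the unstable frame. Four adjacent windows have a common central time, so
\begin{equation}\label{eq:cell}
c_{t,t'}-c_{t-1,t'}-c_{t,t'+1}+c_{t-1,t'+1}=O(\epsilon(t,t')).
\end{equation}

\emph{Step 3: a staircase.} Over one grid step, $a_t$ increases by a factor between $2$ and $\delta^{-0.001}$. Start at the window $(0,t')$, where $t'$ is the least grid time with $1/a_{t'}\le\delta^{0.905}$. If $a_t/a_{t'}\le\delta^{0.905}$, decrease $t'$ by $p$, and otherwise decrease $t$ by $p$. Stop when $t'=0$. Along this staircase,
\begin{equation}\label{eq:area}
\delta^{0.906}\le a_t/a_{t'}\le\delta^{0.904}.
\end{equation}
In particular $t'-t\le L/\lambda$, and the number of steps is bounded.

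Add \eqref{eq:cell} over all unit cells between the staircase and the corner $(0,0)$. The left sides telescope to the corners of this region, and the errors are summable. We obtain
\begin{equation}\label{eq:stair}
\norm{c_{0,0}}\le Cr_0^{0.4}+\sum_{(t,t')\in\text{staircase}}\norm{c_{t,t'}},
\end{equation}
with $C$ independent of $r_0$.

\emph{Step 4: random frames.} By (A3), for arbitrarily small $r_0$, the map $f$ has a chart with $|\gamma(s,u)|\ge cr_0^2$ for some $|s|,|u|\le0.55r_0$. This gap equals $\square\gamma$ for the pairs $(s,0)$ and $(u,0)$.

Choose $s''$ with $|s''|\le0.9r_0$, at distance at least $r_0/5$ from both $0$ and $s$. By additivity, one of the pairs $(s,s'')$ and $(s'',0)$ retains at least half of $|\square\gamma|$. Do the same for $u$, and complete the two resulting pairs to frames. We obtain frames of level $0$ with $\norm{c_{0,0}}\ge2c_0$, where $c_0>0$ does not depend on $r_0$. Fix $r_0$ with $Cr_0^{0.4}\le c_0/2$ in \eqref{eq:stair}. By continuity, $\norm{c_{0,0}}\ge c_0$ for all nearby frames, all $y$ in a ball $V$, and all admissible sequences with small $\ve$.

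Now let $y\in V$. At each grid level choose the $2d$ points of a frame independently and uniformly in the $r_0$-ball. At all other levels choose any frames. With probability bounded below, the random choices are frames and $\norm{c_{0,0}}\ge c_0$. On this event, \eqref{eq:stair} gives $\norm{c_{t,t'}}\gtrsim1$ for some window of the staircase. By \eqref{eq:area}, one of its $d^2$ quadruples then has $|\square\gamma|\ge\delta^{0.91}$ at the central time.

Move from the central time to the nearest grid time $k$, which takes at most $p$ steps. By \eqref{eq:r} and \eqref{eq:area}, the semi-axes stay in $[\delta^{0.46},\delta^{0.445}]$. By Lemma~\ref{lem:gap}, the errors add up to $O(\delta^{1.05})$, while $\square\gamma$ is multiplied by a factor of modulus at least $\delta^{0.001}$. So $|\square\Delta|\ge\delta^{0.94}$ at time $k$.

There are boundedly many windows and quadruples, so one of them has this property with probability bounded below. By \eqref{eq:dist}, its four points at time $k$ are independent, with densities bounded by a constant times the uniform densities on $2S$ and $2U$. The triple $(t,k,t')$ is therefore twisted for a suitable $\varrho$.
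\end{proof}

Fix a triple. If it is twisted at $y$, define the following box in the chart at $y_k$:
\[
\fB(y)=\{(u,s,z):u\in U,\ s\in S,\ |z|\le W\},\qquad W=\delta^{0.8}.
\]
Let $\kappa\fB(y)$ be its dilation by $\kappa$ about the origin. On bounded dilations, Lemma~\ref{lem:gap} applies with $r=\delta^{0.44}$. We record that
\begin{equation}\label{eq:sizes}
r^{1-\theta}\le\delta^{0.4},\qquad r^{2-\theta}\le\delta^{0.87},\qquad r^{2.4}\le\delta^{1.05}.
\end{equation}

\begin{lem}\label{lem:cover}
Suppose $r_0$ is small. For each triple there are points $y^i$ at which it is twisted, such that the boxes $20\fB(y^i)$ have bounded overlap, and the boxes $\fB(y^i)$ contain $y_k$ for every $y$ at which the triple is twisted.
\end{lem}
\begin{proof}
Let $\frac1{10}\le\kappa\le20$ and $x_k=(u,s,z)\in\kappa\fB(y)$. We claim that
\begin{equation}\label{eq:shadow}
d(x_j,y_j)\lesssim r_0e^{-\lambda(j-t)}+\delta^{0.3}\qquad\text{for }t\le j\le k .
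\end{equation}
The orbit of $(0,s,0)$ obeys this bound, by \eqref{eq:dist}. So does the orbit of any point within $O(r)$ of it on its unstable leaf. The point $x_k$ is within $O(W)$ of such a point. Near the orbit of $y$, backward iteration from time $k$ to any time $j\ge t$ expands distances by at most $\delta^{-0.47}$. This follows from Lemma~\ref{lem:standard}(a), uniform continuity, and the lower bound on the semi-axes of $S$. Induction on decreasing $j$ now proves \eqref{eq:shadow}.

Suppose that $\kappa\fB(y)$ meets $\kappa\fB(y')$. Then \eqref{eq:shadow} holds for the pair $y,y'$. The derivative along $E^s$ is H\"older in the base point. As in the proof of \eqref{eq:dist}, the total discrepancy between the derivatives along the two orbits is bounded by
\[
C\sum_{j=t}^kd(y_j,y'_j)^{1-\theta}e^{2\theta(j-t)},
\]
which is small. Hence the ellipsoids $S$ at $y_k$ and at $y'_k$ agree up to a factor close to $1$, after the nearby tangent spaces are identified. The same holds for $U$.

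With this identification, the two charts differ on the boxes by a translation and an error $O(r^{2-\theta})$. This error is much smaller than every side of the boxes. It follows that $\kappa\fB(y')\subset10\kappa\fB(y)$, and symmetrically.

Take a maximal family for which the boxes $\frac1{10}\fB(y^i)$ are disjoint. The inclusion with $\kappa=\frac1{10}$ gives the covering property. The inclusion with $\kappa=20$, together with a comparison of volumes, gives bounded overlap.
\end{proof}

\subsection{Local step}
Put $w=\delta^{1.01}$. At time $k$, define a function $e\ge0$ by
\[
e(x)^2=\delta^2+w^{-D}\int_{B(x,Cw)}|F_k-G_k|^2+w^{-2D}\iint_{B(x,Cw)^2}|G_k(x')-G_k(x'')|^2,
\]
where $C$ is a large constant. By \eqref{eq:cont}, $\norm e\lesssim\eta$.

\begin{lem}\label{lem:local}
Let $(t,k,t')$ be twisted at $y$, and write $\fB=\fB(y)$. There is a $C^1$ function $H$ on $2\fB$ such that
\[
\int_{2\fB}|G_k-H|^2\lesssim\int_{20\fB}\bigl(e^2+\delta^{0.1}|G_k|^2\bigr),\qquad
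\int_{2\fB}\sup_X|dH(X)|^2\lesssim\delta^{-1.88}\int_{20\fB}|G_k|^2 .
\]
The supremum is over unit vectors $X$ within angle $O(\delta^{0.4})$ of $\partial_z$.
\end{lem}
\begin{proof}
Let $\tilde G$ be a mollification of $G_k$ at scale $w$ in the chart. Then $\int_{2\fB}|G_k-\tilde G|^2\lesssim\int_{20\fB}e^2$.

\emph{Invariance under shears.} For $|v|\lesssim r$, let $\Psi^u_v$ be the time-one map of the vector field in $\tilde E^u$ whose $u$-component is $v$. Define $\Psi^s_v$ likewise. These maps are $2$-bi-Lipschitz, because $r\delta^{-0.001}$ is small. The first changes $F_k$ by $O(\delta)$, and the second changes $G_k$ by $O(\delta)$. Comparing averages over balls, we find for either map $\Psi$ that
\begin{equation}\label{eq:move}
|\tilde G(x)-\tilde G(x')|\lesssim e(x)+e(x')\qquad\text{whenever }d(\Psi x,x')\le w .
\end{equation}

Let $x=(u,s,z)$, with $u,u'\in16U$, $s\in16S$ and $|z|\le4W$. Consider the sheared point
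\[
x'=\bigl(u',\,s,\,z+P(s)\cdot(u'-u)\bigr).
\]
By Lemma~\ref{lem:gap}(a), the point $x''=\Psi^u_{u'-u}x$ differs from $x'$ by $O(r^{2-\theta})$ in the $s$-coordinate and by $O(r^{2.4})$ in the $z$-coordinate. A map $\Psi^s_v$ with $|v|\lesssim r^{2-\theta}$ brings $x''$ within $O(r^{2.4})\le w$ of $x'$. Applying \eqref{eq:move} twice gives
\[
|\tilde G(x)-\tilde G(x')|\lesssim e(x)+e(x'')+e(x').
\]
For fixed $u'-u$, both $x\mapsto x'$ and $x\mapsto x''$ have bounded Jacobians. The same reasoning applies to the shears $(u,s,z)\mapsto(u,s',z+Q(u)\cdot(s'-s))$.

Let $g=\zeta(z/W)\tilde G$, where $\zeta$ is smooth, equals $1$ on $[-2,2]$, and is supported in $[-3,3]$. By \eqref{eq:sizes}, a shear changes the cutoff by $O(\delta^{0.07})$. Thus the squared $L^2$ change of $g$ on $16U\times16S\times\bR$ under either family of shears, averaged over $u'$ or $s'$, is
\[
\lesssim\mathcal E:=\int_{20\fB}\bigl(e^2+\delta^{0.1}|G_k|^2\bigr).
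\]

\emph{High frequencies.} Let $\hat g(u,s,\xi)$ be the Fourier transform of $g$ in $z$. Define
\[
a(s,\xi)=\operatorname*{avg}_{u\in16U}e^{i\xi P(s)\cdot u}\hat g,\qquad b(u,\xi)=\operatorname*{avg}_{s\in16S}e^{i\xi Q(u)\cdot s}\hat g .
\]
By Plancherel's theorem and Jensen's inequality,
\[
\int|\hat g-e^{-i\xi P(s)\cdot u}a|^2+\int|\hat g-e^{-i\xi Q(u)\cdot s}b|^2\lesssim\mathcal E .
\]
Hence $\int|a-e^{i\xi\Delta}b|^2\lesssim\mathcal E$. If $|\xi|\ge\delta^{-0.94}$, then $|\square(\xi\Delta)|\ge1$ with probability at least $\varrho$. Linear changes of $s$ and $u$ turn $2S$ and $2U$ into unit balls and preserve the form of $\Delta$. So Lemma~\ref{lem:rigid} applies for each such $\xi$, and gives
\[
\int_{|\xi|\ge\delta^{-0.94}}|\hat g|^2\lesssim\mathcal E .
\]

Let $H$ be the part of $g$ with frequencies $|\xi|<\delta^{-0.94}$. The first inequality of the lemma follows. Relative to the $L^2$ norm of $G_k$ on $20\fB$, the $L^2$ norm of $\partial_zH$ is $O(\delta^{-0.94})$, and those of the other derivatives are $O(1/w)$. Since $\delta^{0.4}/w\le\delta^{-0.94}$, the second inequality follows as well.
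\end{proof}

\subsection{Global step}
\emph{Return to time $0$.} Let $\Phi^\tau$ be the flow of a unit vector field in $\tilde E^c$ near the ball $V$, at time $0$. Let $|\tau|\le C\delta^{0.95}$. By Lemmas~\ref{lem:stair} and~\ref{lem:cover}, for every $x\in V$ there is a triple such that $x_k$ lies in one of the selected boxes $\fB=\fB(y^i)$ of that triple.

The path $\sigma\mapsto(\Phi^\sigma x)_k$, for $\sigma$ between $0$ and $\tau$, has speed $O(\delta^{-0.001})$. It therefore stays in $2\fB$. By the accuracy of the approximation and \eqref{eq:sizes}, its direction is within $O(\delta^{0.4})$ of $\partial_z$. With $H$ as in Lemma~\ref{lem:local},
\begin{multline*}
|G(\Phi^\tau x)-G(x)|\le|G_k-H|(x_k)+|G_k-H|\bigl((\Phi^\tau x)_k\bigr)\\
+C\delta^{-0.001}\left|\int_0^\tau\sup_X|dH(X)|\bigl((\Phi^\sigma x)_k\bigr)\,d\sigma\right|.
\end{multline*}
Square this and integrate over those $x\in V$ for which $x_k\in\fB$. The map $\cT_k$ preserves volume, and $\Phi^\sigma$ has Jacobian close to $1$. Then sum over the boxes, using their bounded overlap, and over the boundedly many triples. This gives
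\[
\int_V|G\circ\Phi^\tau-G|^2\lesssim\eta^2+\delta^{0.1}+\delta^{2(0.95-0.001-0.94)}\lesssim\eta^2 .
\]
Lemma~\ref{lem:frame} now yields, for the concentric ball $V'$ of half the radius and for $w_1=\delta^{0.95}$,
\begin{equation}\label{eq:onV}
\Omega_{Cw_1}(G;V')+\Omega_{Cw_1}(F;V')\lesssim\eta .
\end{equation}

\emph{Spreading.} By (A4) and compactness, every unstable disk of $f$ of a certain fixed radius passes close to the center of $V'$. By Lemma~\ref{lem:standard}(c), the same holds for our sequence if $\ve$ is small. Lemma~\ref{lem:standard}(d) then gives a cover of $\cM$ by boundedly many balls, with Lebesgue number bounded below, and on each ball a map $\Psi$ into the middle of $V'$. The map $\Psi$ slides points a bounded distance along unstable leaves. It is injective and $(1-\theta)$-H\"older, with Jacobian bounded above and below.

If $d(x,x')\le\delta^{0.96}$, then $d(\Psi x,\Psi x')\le w_1$. Also $|F\circ\Psi-F|\lesssim\delta$. Comparing both values of $F$ with its average over $B(\Psi x,w_1)$, we get
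\[
|F(x)-F(x')|\lesssim\delta+o(\Psi x)+o(\Psi x'),\quad\text{where }o(y)^2=w_1^{-D}\int_{B(y,2w_1)}|F-F(y)|^2 .
\]
Integration and \eqref{eq:onV} give $\Omega_{\delta^{0.96}}(F)\lesssim\eta$. Since $\norm{F-G}\le\eta$, the same bound holds for $G$. This completes the proof of the Smoothing Lemma. \qed

\section{Failure of the exponential rate}\label{sec:example}

We prove Theorem~\ref{thm:sharp}(b). The forcing periodically cancels the twist near a fixed point. Between these episodes, arithmetic keeps the phases of all returning trajectories aligned. A similar arithmetic coherence lies behind the short periods of quantized cat maps \cite{FND}.

Use orthonormal eigencoordinates $x=(u,s)$, in which $\mathsf A(u,s)=(\mu u,s/\mu)$ with $\mu>1$, and $\omega=du\wedge ds$. For $\nu=(\nu_u,\nu_s)\in\bZ^2$, the number $\omega(\nu,\mathsf A\nu)=-\sqrt5\,\nu_u\nu_s$ is an integer.

\subsection{One period}
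Fix a smooth cutoff $\chi_0$ near the origin of the torus, equal to $1$ on $B(0,1/10)$. Fix an integer $k_0$ so large that $\sigma=k_0^{-1}us\,\chi_0$ is as small as the given neighborhood requires. For a large integer $k$, put
\[
p=\lceil k\ln k\rceil,\qquad Z=\mu^p,\qquad\rho^2=c/k,
\]
where $c$ is a small constant. A \emph{period} consists of $k_0$ steps with $\sigma_n=\sigma$, followed by $p-k_0$ steps with $\sigma_n=0$.

Suppose that the base point is $x=(u,s)\in B(0,\rho)$ at the start of a period, and $x'=(u',s')\in B(0,\rho)$ at its end. Then $\mathsf A^px=x'+\nu$ for some $\nu\in\bZ^2$. During the first $k_0$ steps the orbit stays where $\chi_0=1$, and the product $us$ is conserved. Reducing by the lattice element $(-\nu,0)$, we get
\[
z'=z+us-\tfrac12\omega(\nu,x').
\]
Since $\nu=(Zu-u',\,s/Z-s')$,
\[
\omega(\nu,x')=Zus'-u's/Z,\qquad\nu_u\nu_s=us+u's'-Zus'-u's/Z .
\]
In terms of $\hat z=z+us/2$, it follows that
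\[
\hat z'-\hat z=\tfrac12\nu_u\nu_s+u's/Z\pmod{\tfrac12}.
\]

By Dirichlet's theorem there is an integer $1\le N\le Z$ such that $N/\sqrt5$ is within $1/Z$ of an integer. As $\sqrt5$ is badly approximable, $N\gtrsim Z$. The integer $\sqrt5\,\nu_u\nu_s$ is $O(Z\rho^2)$. Therefore
\begin{equation}\label{eq:phase}
4\pi N(\hat z'-\hat z)=O(\rho^2)\pmod{2\pi}.
\end{equation}

\subsection{Selecting the returning trajectories}
Let $\psi$ be a smooth function with values in $[0,\pi/2]$, equal to $0$ on $B(0,\rho/2)$ and to $\pi/2$ outside $B(0,\rho)$, whose derivatives of order $j$ are $O(\rho^{-j})$. Put $\chi=\cos\psi$, and
\[
h=\chi e^{-4\pi iN\hat z},\qquad g=\chi e^{4\pi iN\hat z}.
\]
Run $k$ periods. At the first step of each period except the initial one, add $\pm\psi/(4\pi N)$ to $\sigma_n$, with independent fair signs. These terms tend to zero in $C^\infty$ as $k\to\infty$, and they do not affect the base orbit.

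Averaging over one sign multiplies the integrand of $\int h\cdot g\circ\cT_{kp}\,dm$ by $\cos\psi=\chi$, evaluated at the current base point. By \eqref{eq:phase}, the average of this integral over all the signs is
\[
\int\prod_{j=0}^k\chi(\mathsf A^{jp}x)\;e^{iO(k\rho^2)}\,dx .
\]
If $c$ is small, the real part of the phase factor is at least $1/2$.

The unstable slope is badly approximable. So every unstable segment of length $C/\rho$ contains a segment of length $\rho/4$ lying in $B(0,\rho/2)$. Since $Z\rho^2$ is large, a fraction $\gtrsim\rho^2$ of any unstable segment of length $\rho/4$ is mapped by $\mathsf A^p$ onto such segments. By induction, the product in the integrand equals $1$ on a set of measure at least $(c'\rho^2)^{k+1}$. Some choice of the signs therefore gives
\begin{equation}\label{eq:lower}
\left|\int h\cdot g\circ\cT_{kp}\,dm\right|\ge e^{-Ck\ln k},\qquad\norm h_{C^q}+\norm g_{C^q}\lesssim Z^q .
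\end{equation}

\subsection{Concatenation}
Perform these constructions one after another, with a rapidly increasing sequence $k_i$. Suppose the $i$th construction runs from time $t_i$ to time $t_{i+1}$, and denote its data by $h^i,g^i,Z_i,N_i$. We take $k_i$ so large that $t_i\le k_i$, that the $N_i$ are distinct, and that $\norm{h^i\circ\cT_{t_i}}_{C^q}\le Z_i^{q+1}$. Then
\[
h=\sum_iZ_i^{-q-2}\,h^i\circ\cT_{t_i},\qquad g=\sum_i\pm Z_i^{-q-2}g^i
\]
are $C^q$ functions of mean zero.

Fibered maps preserve the frequency in $z$. So $\int h\cdot g\circ\cT_n\,dm$ is a sum of one term for each $i$. At the time $n=t_{i+1}$, the $i$th term has modulus at least $e^{-Ck_i\ln k_i}$, by \eqref{eq:lower}. Choose the $i$th sign so that adding the earlier terms does not decrease this modulus. The later terms are negligible if $k_{i+1}$ is large enough.

Since $n\asymp k_i^2\ln k_i$, we have $k_i\ln k_i\asymp\sqrt{n\ln n}$. Passing to a subsequence, we may replace $h$ and $g$ by their real or imaginary parts. The densities $\rho^1=1+c''h$ and $\rho^2=1$, with $c''>0$ small, prove the claim. \qed

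\appendix

\section{Rigidity of phases that are linear in one variable}

Let $\bB$ be the unit ball of $\bR^d$.

\begin{lem}\label{lem:rigid}
For every $\varrho>0$ there is $c>0$ with the following property. Let $P,Q:8\bB\to\bR^d$ be measurable, and put $\Delta(s,u)=P(s)\cdot u-Q(u)\cdot s$. Suppose that $|\square\Delta|\ge1$ with probability at least $\varrho$, for independent uniform $s,s',u,u'\in\bB$. Then, for all $a,b\in L^2(8\bB)$,
\[
\operatorname*{avg}_{s,u\in8\bB}\bigl|a(s)-e^{i\Delta(s,u)}b(u)\bigr|^2\ge c\operatorname*{avg}_{s\in8\bB}|a(s)|^2 .
\]
\end{lem}
\begin{proof}
Normalize $\operatorname{avg}|a|^2=1$, and suppose that the left side equals $\epsilon^2$, with $\epsilon$ small. We show that $|\square\Delta|\ge1$ then has probability $O(\epsilon)$.

The independent variables $|a(s)|$ and $|b(u)|$ are $\epsilon$-close in $L^2$, so both are within $O(\epsilon)$ of the constant $1$. We may thus take $a$ and $b$ unimodular, at a cost $O(\epsilon)$. Then $e^{i\Delta}$ is close to $a\bar b$. Writing $[x]$ for the distance from $x$ to $2\pi\bZ$, we get
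\begin{equation}\label{eq:mod}
\operatorname{avg}\,[\square\Delta]\lesssim\epsilon ,
\end{equation}
where the average is over $(8\bB)^4$.

\emph{Second differences.} Let $s,s',v$ be independent and uniform in $4\bB$. For a function $\varphi$, put
\[
\partial\varphi=\varphi(s+v)-\varphi(s)-\varphi(s'+v)+\varphi(s').
\]
Take $\varphi(s)=\Delta(s,u)-\Delta(s,u')$. The part of $\varphi$ that involves $Q$ is linear in $s$, so $\partial\varphi=\partial P\cdot(u-u')$. By \eqref{eq:mod}, the average of $[\partial P\cdot(u-u')]$ is $O(\epsilon)$. For every vector $\xi$,
\[
\operatorname*{avg}_{u,u'}\,[\xi\cdot(u-u')]\gtrsim\min(|\xi|,1).
\]
Hence $\operatorname{avg}\min(|\partial P|,1)\lesssim\epsilon$. So $\partial\varphi$ is usually small as a real number, and not only modulo $2\pi$.

Now fix $(u,u')$. By \eqref{eq:mod} there is a constant $\varphi_0$ such that $[\varphi(s)-\varphi_0]$ is small on average. Let $n(s)$ be the integer nearest to $(\varphi(s)-\varphi_0)/2\pi$. There is a number $\epsilon'=\epsilon'(u,u')$, whose average is $O(\epsilon)$, such that each of the following fails with probability at most $\epsilon'$:
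\[
|\varphi(s)-\varphi_0-2\pi n(s)|<\tfrac14\quad(s\in8\bB),\qquad\qquad\partial n=0 .
\]
We may discard the pairs $(u,u')$ for which $\epsilon'$ exceeds a small constant.

\emph{Self-correction.} Fix any $v\in2\bB$. Let $s,s'$ be independent and uniform in $2\bB$, and put $v'=s'-s$. Let $s''$ be an independent uniform point of $4\bB$. With probability $1-O(\epsilon')$,
\[
n(s+v+v')-n(s+v)=n(s''+v')-n(s'')=n(s+v')-n(s).
\]
That is, $n(s'+v)-n(s')=n(s+v)-n(s)$. So for \emph{every} $v\in2\bB$ there is an integer $N(v)$ such that $n(s+v)-n(s)=N(v)$ for all but a fraction $O(\epsilon')$ of $s\in2\bB$.

Choose $s\in\bB$ that is not exceptional for $v$ or for $v/2$, and such that $s+v/2$ is not exceptional for $v/2$. This shows that $N(v)=2N(v/2)$. Thus the integer $N(v)$ is divisible by every power of $2$, and so $N(v)=0$.

Consequently $n(s)=n(s')$ with probability $1-O(\epsilon')$ for $s,s'\in\bB$. With the same probability, $|\square\Delta|=|\varphi(s)-\varphi(s')|<1$. Averaging over $u,u'\in\bB$ finishes the proof.
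\end{proof}

\section{Uniform H\"older continuity of the bundles}\label{app:holder}

\begin{proof}[Proof of Lemma~\ref{lem:standard}(a) and (b)]
By (A2), all unit unstable vectors at a point grow under $f^n$ by comparable factors, and all unit stable vectors by the reciprocal factor. Together with (A1), this gives (a) for $f$, with $\theta=0$ and some constant $C_f$. Choose $N$ with $e^{\theta N}$ much larger than $C_f$. For small $\ve$, (a) holds over any block of $N$ steps with the factor $e^{\theta N}$. Since $a_{n,k}$ is a cocycle, multiplying over the blocks proves (a).

For (b), let $E$ be $E^u$ or $E^{cu}$. Take $x,x'$ at time $0$, at a small distance $d_0$. Let $d_j$ be their distance at time $-jN$, and let $\vartheta_j$ be the angle between the spaces $E$ at the two points at that time. Put $\alpha_j=a_{0,-jN}(x_{-jN})$.

As long as the two orbits stay within a small distance $\rho_1$, part (a) and uniform continuity give
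\[
d_j\le e^{C\theta jN}\alpha_jd_0,\qquad\vartheta_j\le e^{C\theta N}\frac{\alpha_j}{\alpha_{j+1}}\vartheta_{j+1}+C'd_{j+1}.
\]
The second inequality expresses the contraction of nearby subspaces toward $E$, together with the Lipschitz dependence of the derivative of a block on the base point. The constant $C$ does not depend on $\theta$.

Let $J$ be the last index before the bound on $d_j$ exceeds $\rho_1$. Then $JN\le\lambda^{-1}\ln(1/d_0)+O(1)$ and $\alpha_J^{-1}\lesssim e^{C\theta JN}d_0$. Iterating the second inequality gives
\[
\vartheta_0\lesssim(J+1)e^{2C\theta JN}d_0\lesssim d_0^{\,1-C''\theta},
\]
where $C''$ does not depend on $\theta$. Since $\theta$ is arbitrary, this proves (b) for $E^u$ and $E^{cu}$. Reversing time gives the claim for $E^s$ and $E^{cs}$. Finally, $E^c$ is the transverse intersection $E^{cu}\cap E^{cs}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH} L. Auslander, L. Green and F. Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton, 1963.

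\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, Self-testing/correcting with applications to numerical problems, \emph{J. Comput. System Sci.} 47 (1993).

\bibitem{BP} M. Brin and Ya. Pesin, Partially hyperbolic dynamical systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974).

\bibitem{BW} K. Burns and A. Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010).

\bibitem{Ch} N. Chernov, Markov approximations and decay of correlations for Anosov flows, \emph{Ann. of Math.} 147 (1998).

\bibitem{DL} M. Demers and C. Liverani, Projective cones for sequential dispersing billiards, \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{Do} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).

\bibitem{FW} A. Fannjiang and L. Wo{\l}owski, Noise induced dissipation in Lebesgue-measure preserving maps on $d$-dimensional torus, \emph{J. Stat. Phys.} 113 (2003).

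\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, Scarred eigenstates for quantum cat maps of minimal periods, \emph{Comm. Math. Phys.} 239 (2003).

\bibitem{GS} A. Gorodnik and R. Spatzier, Exponential mixing of nilmanifold automorphisms, \emph{J. Anal. Math.} 123 (2014).

\bibitem{GPS} M. Grayson, C. Pugh and M. Shub, Stably ergodic diffeomorphisms, \emph{Ann. of Math.} 140 (1994).

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HK} S. Hurder and A. Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} 72 (1990).

\bibitem{LT} J. Lepp\"anen and H. Takahasi, Decay of correlations and normal approximation for nonstationary heterochaos baker maps, arXiv:2608.29135.

\bibitem{Li} C. Liverani, On contact Anosov flows, \emph{Ann. of Math.} 159 (2004).

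\bibitem{OSY} W. Ott, M. Stenlund and L.-S. Young, Memory loss for time-dependent dynamical systems, \emph{Math. Res. Lett.} 16 (2009).

\bibitem{Pl} J. Plante, Anosov flows, \emph{Amer. J. Math.} 94 (1972).

\bibitem{PSW} C. Pugh, M. Shub and A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997).

\bibitem{St} M. Stenlund, Non-stationary compositions of Anosov diffeomorphisms, \emph{Nonlinearity} 24 (2011).

\bibitem{SYZ} M. Stenlund, L.-S. Young and H. Zhang, Dispersing billiards with moving scatterers, \emph{Comm. Math. Phys.} 322 (2013).

\bibitem{Ts} M. Tsujii, Exponential mixing for generic volume-preserving Anosov flows in dimension three, \emph{J. Math. Soc. Japan} 70 (2018).

\bibitem{TZ1} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).

\bibitem{TZ2} M. Tsujii and Z. Zhang, Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow, arXiv:2604.18891.

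\bibitem{Wi} A. Wilkinson, Stable ergodicity of the time-one map of a geodesic flow, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\end{thebibliography}

\end{document}
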